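# Painlevé transcendents in non-integrable modified KdV equations with non-zero boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation
$$q_t+q_{xxx}=F(q)_x,\qquad q(x,0)\to q_\infty,\quad x\to\pm\infty,$$
for any smooth real $F$ with $F''(q_\infty)\ne0$, $F'''(q_\infty)\ge0$ and $F''''(q_\infty)=0$. We prove that small localized perturbations of the background, with mean of the appropriate sign, never form solitons and disperse for all time. In the transition region of width $t^{1/3}$ around the sound front, their leading term is given by the Hastings–McLeod solution of the Painlevé II equation. The same holds for generic solitonless data of any size when the non-integrable part of $F$ is weak. The proof propagates a Hardy inequality for the Lax operator and combines it with a virial identity and localized Morawetz estimates.

**Keywords:** Generalized mKdV equation, non-zero boundary conditions, non-integrable perturbations, Painlevé transcendents, long-time asymptotics.

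*Mathematics Subject Classification:* 35Q53; 35B40; 37K55; 34M55.

## 1. Introduction

This paper concerns the long-time behavior of real solutions of
$$q_t+q_{xxx}=F(q)_x,\qquad q(x,0)\to q_\infty,\quad x\to\pm\infty, \tag{1.1}$$
where $F\in C^\infty(\mathbb R)$ satisfies
$$F''(q_\infty)\neq0,\qquad F'''(q_\infty)\ge0,\qquad F''''(q_\infty)=0. \tag{1.2}$$
For $F(q)=2q^3$ and $q_\infty=1$ this is the defocusing modified Korteweg–de Vries (mKdV) equation with non-zero boundary conditions, the real third-order member of the Hirota family. Inverse scattering is available for (1.1) only when $F$ is a polynomial of degree at most three.

For integrable equations, Painlevé transition regions are well understood. Ablowitz and Segur [1] found the one for the KdV equation, and Deift, Venakides and Zhou [4] studied the adjacent collisionless shock. Deift and Zhou [5] treated the mKdV equation on a zero background. On a non-zero background, generic data produce the Hastings–McLeod solution. This was shown by Wang and Fan [24] for the defocusing nonlinear Schrödinger (NLS) equation, by Wang, Xu and Fan [25] for the mKdV equation, and by Lin and Fan [18] for the Hirota equation. These proofs rest on an exact Riemann–Hilbert problem.

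Much less is known without integrability. On a zero background with a cubic leading nonlinearity, the methods of Hayashi and Naumkin [13], Germain, Pusateri and Rousset [9] and Harrop-Griffiths [11] give small Ablowitz–Segur profiles for small data. Deift and Zhou [6] proved that the large-data asymptotics of the defocusing NLS equation survive weak higher-order perturbations. Cuccagna and Jenkins [2] suggested that such a theory might extend to a non-zero background.

On a non-zero background, however, the leading nonlinearity is quadratic, and it does not remain perturbative even for small data. For KdV data of size $\varepsilon$, Ifrim, Koch and Tataru [14] proved linear decay up to time $\varepsilon^{-3}$, when solitons can emerge. They named convergence to a self-similar solution as one possible later behavior. For non-integrable equations, Muñoz and Ponce [20] obtained local decay under an a priori $L^1$ bound.

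It is therefore natural to ask whether the Hastings–McLeod front is a consequence of integrability or a stable feature of the dynamics. We show that it is stable within the class (1.2).

### 1.1 Main results

Write $q=q_\infty+6F''(q_\infty)^{-1}u(x+F'(q_\infty)t,t)$ and $\gamma^2=3F'''(q_\infty)/F''(q_\infty)^2$, with $\gamma\ge0$. Then (1.1) becomes the case $\delta=1$ of
$$u_t+u_{xxx}=\big(3u^2+2\gamma^2u^3+\delta g(u)\big)_x,\qquad u(x,0)=\varepsilon u_0(x), \tag{1.3}$$
where $g$ is smooth and $g(u)=\mathcal O(u^5)$ as $u\to0$.

For a real Schwartz function $u$, put
$$U=u+\gamma u_x+\gamma^2u^2,$$
and let $\psi$ solve $\psi''=U\psi$ with $\psi(+\infty)=1$. We call $u$ **admissible** if $\psi$ is positive and unbounded. Equivalently, $L=-\partial_x^2+U$ has no eigenvalue and no zero resonance. This is the generic solitonless case of the integrable theory. Every nonzero $u\ge0$ is admissible.

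**Theorem 1.1.** *Let $\gamma\ge0$, let $g\in C^\infty(\mathbb R)$ be real with $g(u)=\mathcal O(u^5)$, and let $u_0$ be a real Schwartz function. Assume one of the following.*

- *Case I (small data): $\delta=1$, $\int u_0>0$, and $\varepsilon>0$ is sufficiently small.*
- *Case II (large data): $\varepsilon=1$, $u_0$ is admissible, and $\delta\ge0$ is sufficiently small.*

*Then the solution of (1.3) is global and has the following properties.*

*(a) $u(t)$ is admissible for every $t\ge0$.*

*(b) For every $\eta>0$ and $t\ge1$,*
$$\|u(t)\|_{L^4}\le C_\eta t^{-1/4+\eta},\qquad \|u(t)\|_{L^\infty}\le C_\eta t^{-1/3+\eta}.$$

*(c) There is an absolute constant $\tau>0$ such that, for every $C>0$ and uniformly for $x\ge-Ct^{1/3}$,*
$$u(x,t)=(3t)^{-2/3}\big(p(s)^2-p'(s)\big)+\mathcal O(t^{-2/3-\tau}),\qquad s=\frac{x}{(3t)^{1/3}}, \tag{1.4}$$
*as $t\to\infty$. Here $p$ is the Hastings–McLeod solution:*
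$$p''=2p^3+sp,\qquad p(s)\sim\operatorname{Ai}(s),\quad s\to+\infty.$$

We point out three features of the result.

- To our knowledge, this is the first Hastings–McLeod asymptotic formula for localized solutions of a non-integrable equation. The leading term depends on none of $u_0,\varepsilon,\gamma,g$. In particular it does not become small with $\varepsilon$, so Case I describes the nonlinear regime beyond the time scale of [14].
- An arbitrarily small change of a potential can create an eigenvalue, and hence a soliton that later crosses the front. We exclude this by measuring the perturbation relative to the quadratic form of $L(t)$.
- No Riemann–Hilbert problem is used, and no asymptotic description of the collisionless shock is needed.

We do not treat complex solutions, data containing solitons, or $F'''(q_\infty)<0$. We also do not treat a quartic term in $g$. Heuristically that term is critical: it leaves a wake $\partial_x\int u^4dt$ of order $x^{-2}$, which is the order of the Hardy potential.

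### 1.2 Outline of this paper

Section 2 reduces (1.3) to forced KdV and mKdV equations and sets up a continuity argument. Section 3 proves parts (a) and (b). The virial identity there is an analogue of the pseudo-conformal law [10], built on a variant of the vector field of [13]. The Morawetz estimates use Tao's monotonicity [22], in an interaction form related to that of Dodson [7]. Section 4 proves part (c) by following the reflection coefficient on a line above the real axis. Such contour shifts in the Marchenko kernel appear in Rybkin's work [21] on KdV. Appendix A recalls the Painlevé II model.

### 1.3 Some notation

- $\|\cdot\|_p$ is the $L^p(\mathbb R)$ norm in $x$, $\langle x\rangle=(1+x^2)^{1/2}$ and $x_\pm=\max(\pm x,0)$.
- $A\lesssim B$ means $A\le CB$. Constants may depend on $u_0,\gamma,g$. In Sections 2 and 3 they do not depend on $\varepsilon$, $\delta$ or the time interval.
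- $A\lessapprox B$ means $A\le C_\eta t^\eta B$ for every $\eta>0$.
- For small $c>0$ and large $T$, $A\lesssim_cB$ means $A\le C_cT^{Cc}B$, where $C$ is absolute.
- $\mathfrak u=|u|+|U|$ and $t_1=\varepsilon^{-5/3}$.

## 2. The Gardner and Miura transformations

In both cases of the theorem, $\varepsilon,\delta\le1$ and $\varepsilon\delta$ is small.

### 2.1 A forced KdV equation

By Kato's theory [17], (1.3) has a unique Schwartz solution, which persists while its $H^1$ norm is bounded. Conservation of the $L^2$ norm and the energy, with a continuity argument, gives $\|u(t)\|_{H^1}\lesssim\varepsilon$ for small $\varepsilon\delta$. The solution is therefore global.

Applying $1+\gamma\partial_x+2\gamma^2u$ to (1.3), as in Gardner's transformation [19], gives
$$U_t+U_{xxx}-6UU_x=\Gamma_x,\qquad \Gamma=\delta\big(g_0(u)+\gamma g'(u)u_x\big), \tag{2.1}$$
where $g_0'=(1+2\gamma^2u)g'$ and $g_0(0)=0$. We have $|\gamma u_x|\lesssim\mathfrak u$ and $\Gamma_x=\delta(g'(u)U_x+\gamma g''(u)u_x^2)$. Hence
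$$|\Gamma|\lesssim\delta\mathfrak u^5,\qquad|\Gamma_x|\lesssim\delta\mathfrak u^4\|u\|_{W^{2,\infty}}. \tag{2.2}$$
If $\gamma>0$, then
$$u(x)=\frac1\gamma\int_{-\infty}^x\exp\Big(-\frac{x-y}\gamma-\gamma\int_y^xu\Big)U(y)\,dy. \tag{2.3}$$
Since $\|u\|_2\lesssim1$, the kernel is $\mathcal O(e^{-(x-y)/2\gamma})$. Thus $L^p$ bounds for $U$ with slowly varying weights also hold for $\mathfrak u$.

### 2.2 The Jost function at zero energy

Let $Q(\varphi)=\int|\varphi_x|^2+U|\varphi|^2$. The next facts are standard; see [3, 15].

If $Q\ge0$, then $\psi>0$. If $\psi>0$, the function $v=\psi_x/\psi$ satisfies
$$U=v_x+v^2,\qquad Q(\varphi)=\|D\varphi\|_2^2,\qquad D\varphi:=\varphi_x-v\varphi=\psi(\varphi/\psi)_x .$$
If $u$ is admissible, then $\psi=\beta(b-x)$ up to a rapidly decreasing function as $x\to-\infty$, for some $\beta>0$ and $b\in\mathbb R$. So $v\sim1/(x-b)$ at $-\infty$, while $v$ decreases rapidly at $+\infty$. The Cauchy–Schwarz inequality gives
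$$|\varphi(x)|^2\le G(x)Q(\varphi),\qquad G(x):=\psi(x)^2\int_{-\infty}^x\psi^{-2}. \tag{2.4}$$
The constant $G(x)$ is optimal and grows at most linearly.

It follows that $u$ is admissible exactly when $\int_{-1}^1|\varphi|^2\le CQ(\varphi)$ for some $C$, and that admissibility is an open condition. The claim about $u\ge0$ follows from $Q(\varphi)=\int|\varphi_x-\gamma u\varphi|^2+u|\varphi|^2$.

**Lemma 2.1.** *The initial datum is admissible, and $G(x,0)\lesssim\varepsilon^{-1}+|x|$.*

*Proof.* Only Case I needs an argument. There $\int U\gtrsim\varepsilon$, and $|\varphi(x)-\varphi(0)|\le|x|^{1/2}\|\varphi_x\|_2$. Therefore
$$Q(\varphi)\ge(1-C\varepsilon)\|\varphi_x\|_2^2+C^{-1}\varepsilon|\varphi(0)|^2-C\varepsilon|\varphi(0)|\|\varphi_x\|_2\gtrsim\|\varphi_x\|_2^2+\varepsilon|\varphi(0)|^2.\qquad\square$$

While $u$ is admissible, Miura's identity gives $v_t+v_{xxx}-6v^2v_x=h$, where $h_x+2vh=\Gamma_x$. Thus
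$$h=\Gamma+2\psi^{-2}\int_x^\infty\psi^2v\Gamma,\qquad\|h-\Gamma\|_1\le2\int G|v\Gamma|. \tag{2.5}$$
Put
$$\rho=v^2,\qquad e=v_x^2+v^4,\qquad j=3v_{xx}^2+24v^2v_x^2+4v^6 .$$
Direct differentiation yields
$$\rho_t+\rho_{xxx}=(3e+\Gamma-h)_x,\qquad e_t+e_{xxx}=j_x+S, \tag{2.6}$$
where $S=2v_x\Gamma_x+4(v^3-vv_x)h$. Moreover $\int\rho=\int(u+\gamma^2u^2)\lesssim\varepsilon$ and $\int e=\int U^2\lesssim\varepsilon^2$. In particular $\|v\|_\infty^2\lesssim\varepsilon^{3/2}$.

### 2.3 A virial identity

Define $\Lambda=xv-3tv_{xx}+3tv^3$ and
$$I(t)=\int x^2U+6txU^2+9t^2(U_x^2+2U^3)+4tv^3 .$$

**Lemma 2.2.** *While $u$ is admissible,*
$$I'=t\int(36v^2v_x^2+12v^6)+4\int v^3+\mathcal R, \tag{2.7}$$
$$I=\int_{-\infty}^0(\Lambda-1)^2+\int_0^\infty(\Lambda^2-2\Lambda)-b+6t\int v^3+t^2\int(36v^2v_x^2+9v^6), \tag{2.8}$$
*where*
$$\mathcal R=12t\int v^2h-\int\Gamma\,\big(2x+12tU+12txU_x+108t^2UU_x-18t^2U_{xxx}\big).$$

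*Proof.* The terms containing $\Gamma$ or $h$ make up $\mathcal R$. Omitting them, we have
$$\frac d{dt}\int x^2U=-6\int xU^2,\qquad\frac d{dt}\int xU^2=-\int(3U_x^2+4U^3),\qquad\frac d{dt}\int v^3=-3\int v_x^3,$$
and $\int U_x^2+2U^3$ is constant. Since $\int U^3=\int v_x^3+3v^2v_x^2+v^6$, this proves (2.7).

For (2.8), use
$$\int xU^2=\int\big(xe-\tfrac23v^3\big),\qquad\int U_x^2+2U^3=\int v_{xx}^2+10v^2v_x^2+2v^6 .$$
Expanding $\Lambda^2$ and integrating by parts gives
$$I=\lim_{A\to\infty}\Big[\int_{-A}^\infty(\Lambda^2-2xv)-A^2v(-A)\Big]+t^2\int(36v^2v_x^2+9v^6).$$
Now insert $xv=\Lambda+3tv_{xx}-3tv^3$ and $-A^2v(-A)=A-b+o(1)$. $\square$

### 2.4 A basic bootstrap assumption

Define
$$\mathcal D=\sup_{\varphi\ \mathrm{real}}\frac{|\int\Gamma_x\varphi^2|}{Q(\varphi)},\qquad\mathcal K=\|e\|_\infty\|h-\Gamma\|_1+\|S\|_1,$$
$$\mathcal N=\delta\|u\|_{W^{2,\infty}}^4+\mathcal D+\langle t\rangle^{-1}|\mathcal R|+\langle t\rangle^{1/2}\mathcal K .$$
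Integration by parts gives
$$\int\Gamma_x\varphi^2=-2\int\Gamma\varphi D\varphi-2\int v\Gamma\varphi^2. \tag{2.9}$$
By (2.4), (2.5) and (2.9), $\mathcal N$ is locally bounded while $u$ is admissible.

Let $[0,T_*)$ be the maximal interval on which
$$u(t)\text{ is admissible and }\int_0^t\mathcal N<1. \tag{2.10}$$
We shall show that $T_*=\infty$. A *dyadic interval* means $\mathcal I=[T,2T]\cap[0,T_*)$ with $t_1\le T<T_*$.

## 3. Dispersive decay and absence of solitons

Throughout this section $t<T_*$.

### 3.1 Sobolev and Hardy bounds

**Lemma 3.1.** *For all integers $m,n\ge0$, $\|\langle x\rangle^m\partial_x^nu\|_2\lesssim\varepsilon\langle t\rangle^m$.*

*Proof.* The $n$th KdV integral has the form $\mathcal H_n=\int(\partial^nU)^2+P_n(U,\dots,\partial^{n-1}U)$. Here $P_n$ is a polynomial whose terms have degree at least three, and for $n\ge2$ it is at most quadratic in $\partial^{n-1}U$ [19].

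We argue by induction on $n$, using $\|u\|_{H^n}+\gamma\|u\|_{H^{n+1}}\lesssim\|U\|_{H^n}$. Differentiate $\mathcal H_n$ by (2.1), and integrate by parts once in $\int g'(u)\partial^nU\partial^{n+1}U$. The usual product and commutator estimates give
$$|\mathcal H_n'|\lesssim\delta\|u\|_{W^{2,\infty}}^4\|U\|_{H^n}^2 .$$
Gronwall's inequality and (2.10) prove the case $m=0$. Next,
$$\frac d{dt}\|\langle x\rangle^mu\|_2^2\lesssim\int\langle x\rangle^{2m-1}(u^2+u_x^2)\lesssim\|\langle x\rangle^mu\|_2^{2-1/m}\|u\|_{H^{2m}}^{1/m}.$$
This proves the case $n=0$. The rest follows by interpolation. $\square$

In particular, for every $\eta>0$ and $N$, the function $u$ and its derivatives are $\mathcal O(|x|^{-N})$ on $|x|\ge t^{1+\eta}$, $t\ge1$. In integrals containing a factor of $\mathfrak u$ we may therefore assume $|x|\lessapprox t$.

Put $X_0(t)=\langle t\rangle^{1/3}+\int_0^t\|v\|_\infty^2$.

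**Lemma 3.2.** *For $X\ge X_0(t)$ and $x_0\in\mathbb R$,*
$$\int_{|x-x_0|\le X}|\varphi|^2\lesssim X(|x_0|+X+\varepsilon^{-1})Q(\varphi). \tag{3.1}$$
*If $\log\psi$ has oscillation $\mathcal O(1)$ on $[x-\ell,x]$, then*
$$G(x)\lesssim(1+X_0/\ell)(|x|+X_0+\ell+\varepsilon^{-1}). \tag{3.2}$$

*Proof.* Extend a real Schwartz function $\varphi$ from time $t$ to $[0,t]$ by the Lax evolution
$$\varphi_t=-4\varphi_{xxx}+6U\varphi_x+3U_x\varphi .$$
By (2.1), $\frac d{dt}Q(\varphi)=\int\Gamma_x\varphi^2$. Since $\int\mathcal D\le1$, the values of $Q(\varphi)$ at different times are comparable.

Let $m=\operatorname{sech}((x-x_0)/X)$. Using $\varphi_x^2+U\varphi^2=(D\varphi)^2+(v\varphi^2)_x$, we find
$$\begin{aligned}\frac d{dt}\int m\varphi^2&=\int m'''\varphi^2-6m'\big(\varphi_x^2+(D\varphi)^2\big)-6m''\varphi D\varphi\\&\lesssim\big(X^{-3}+X^{-1}\|v\|_\infty^2\big)\int m\varphi^2+X^{-1}Q(\varphi).\end{aligned}$$
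Gronwall's inequality and Lemma 2.1 give (3.1).

On $[x-\ell,x]$, the identity $D\varphi=\psi(\varphi/\psi)_x$ gives
$$\varphi(x)^2\lesssim\ell^{-1}\int_{x-\ell}^x\varphi^2+\ell Q(\varphi).$$
Taking $X=X_0+\ell$ in (3.1) proves (3.2). $\square$

### 3.2 Estimates at a fixed time

For $t\ge t_1$ define
$$E(t)=t^{-1}+t^{-2}\|\Lambda-\mathbf 1_{x<0}\|_2^2+\int(v^2v_x^2+v^6).$$

**Lemma 3.3.** *We have $I(t_1)\lesssim t_1$ and $E\lesssim1$. For every $\eta>0$,*
$$tE\lesssim I/t+C_\eta t^\eta,\qquad(I/t)'\le3\int v^6+C_\eta t^{\eta-1}+|\mathcal R|/t. \tag{3.3}$$

*Proof.* Let $A=C_\eta t^{1+\eta}$ with $C_\eta$ large. By Lemma 3.1 and the Volterra equations for $\psi$, the function $v$ and its derivatives are $\mathcal O(x^{-N})$ on $x\ge A$. For the same reason, if $b>0$ then $\psi$ is comparable to $\beta(b-x)$ on $x\le-A$.

Suppose $b\ge2A$. Take $\varphi=\psi\zeta$, where $\zeta$ rises linearly from $0$ to $1$ on $[-2b,-b]$ and is cut off arbitrarily slowly at $+\infty$. Then $Q(\varphi)\lesssim\beta^2b$. Since $X_0+\varepsilon^{-1}\lesssim t$, (3.1) gives $\beta^2b^2A\lesssim A^2\beta^2b$. Hence $b\lesssim A$ in every case.

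Now (2.8) implies
$$I+C_\eta t^{1+\eta}\ge\tfrac12\|\Lambda-\mathbf 1_{x<0}\|_2^2+t^2\int(36v^2v_x^2+9v^6).$$
Together with (2.7), this proves (3.3). Finally, (2.7) and (2.10) give $I\lesssim\varepsilon^3t^2+\langle t\rangle$, which proves the first two claims. $\square$

Introduce
$$k(x)=\big(x^2/t^2+E^{4/5}\big)^{1/4},\qquad w=v_{xx}-\frac{xv}{3t}=v^3-\frac\Lambda{3t}.$$
The function $k$ plays the role of a local wave number. It satisfies $tk^3\ge1$ and $|k_x|\le1/(tk)$. By the definition of $E$,
$$\int|wf|\lesssim E^{1/2}\|f\|_2+t^{-1}\|f\|_1. \tag{3.4}$$

**Lemma 3.4.** *For $t\ge t_1$,*
$$\|x_+v/t\|_2^2+\int\frac{|x|}tv^4+\int\frac{\mathfrak u^4}{k^2}\lesssim E,\qquad k^2|v|^3+\frac{\mathfrak u^3}k\lesssim E. \tag{3.5}$$

*Proof.* First, $|v|^5\lesssim\int|v|^3|vv_x|\lesssim E$. In particular $|v|\lesssim k$.

Multiplying $w$ by $x_+v/3t$ and integrating gives
$$\|x_+v/3t\|_2^2\le\|w\|_{L^2(0,\infty)}\|x_+v/3t\|_2+v(0)^2/6t .$$
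This bounds the first term in (3.5), and shows that $\tilde w=v_{xx}+x_-v/3t$ also satisfies (3.4). The second term is bounded by means of
$$\int\frac{x_-v^4}{3t}=3\int v^2v_x^2+\int\tilde wv^3,\qquad\int \frac{x_+v^4}t\le\|x_+v/t\|_2\|v^3\|_2 .$$

Let $H=\int v_x^4/k^2=-\int v(v_x^3/k^2)_x$. Then
$$H\lesssim\int\frac{|v|v_x^2|w|}{k^2}+v^2v_x^2+\frac{|v||v_x|^3}{tk^4}\lesssim E+(EH)^{1/2}.$$
Here we used (3.4) and $t^{-1}\|v/k\|_2\lesssim E^{4/5}$. Hence $H\lesssim E$. Since $v^8/k^2\lesssim v^6$, the third term in (3.5) is bounded.

Next let $Y=v_x^2+x_-v^2/3t$, so that $Y_x=2v_x\tilde w-\mathbf 1_{x<0}v^2/3t$. Integrating $(Y^{3/2}/k)_x$ gives
$$\frac{Y^{3/2}}k\lesssim\int\Big(\frac{v_x^2}k+|vv_x|\Big)|\tilde w|+\frac1t\int\Big(|v|^3+\frac{|v_x|^3}{k^3}\Big)\lesssim E .$$
The last step uses (3.4) together with
$$\int\frac{v_x^2}k\lesssim1+(tH)^{1/2},\qquad\int\frac{|v_x|^3}{k^3}\le H^{3/4}\Big(\int k^{-6}\Big)^{1/4}\lesssim t^{1/4}E^{11/20}.$$
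Thus $|v_x|^3\lesssim kE$ everywhere. Combined with $|v|^5\lesssim E$, the bound for $Y$ also gives $k^2|v|^3\lesssim E$ on $x\le0$. On $x>0$ the same bound follows from
$$\frac{x|v|^3}t\lesssim\int_0^\infty\frac{|v|^3}t+\Big|\frac{xv}t\Big||vv_x|\lesssim E.$$
Finally use $U=v_x+v^2$ and (2.3). $\square$

### 3.3 A localized Morawetz estimate

By (3.3), the remaining task in bounding $E$ is to control the time integral of $\int v^6$.

Let $\chi_R(x)=(\pi R)^{-1}\operatorname{sech}(x/R)$. For $1\le R\le R'$, let $a$ be the odd function with
$$a'=\chi_R*\chi_R-\chi_{R'}*\chi_{R'} .$$
Then $|a(x)|\lesssim e^{-|x|/2R'}$ and $\|a'\|_1\le2$. Given a weight $W\ge0$, put $f_R=\chi_R*(Wf)$ and
$$\mathcal M=\iint a(x-y)(W\rho)(x)(We)(y)\,dx\,dy,\qquad\mathcal B_R=\int\big(\rho_Rj_R-3e_R^2\big).$$

With $\sigma=v^3-v_{xx}=(\Lambda-xv)/3t$, we have
$$e=v\sigma+\tfrac12\rho_{xx},\qquad j=3\sigma^2+6v^2v_x^2+v^6+\tfrac32(v^4)_{xx}. \tag{3.6}$$
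It follows that
$$\mathcal B_R=\int3\Delta_R+\rho_R(6v^2v_x^2+v^6)_R+\mathcal E_R, \tag{3.7}$$
where
$$\Delta_R=\rho_R(\sigma^2)_R-(v\sigma)_R^2,\qquad\mathcal E_R=\tfrac32\rho_R\big((v^4)_{xx}\big)_R-3(v\sigma)_R(\rho_{xx})_R-\tfrac34(\rho_{xx})_R^2 .$$
The Gram determinant $\Delta_R(y)$ is unchanged when $\sigma$ is replaced by $\sigma+yv/3t$. Hence
$$0\le\Delta_R(y)\lesssim\frac{\rho_R(y)}{t^2}\int\chi_R(y-x)W\big(\Lambda^2+(x-y)^2\rho\big)dx. \tag{3.8}$$

**Lemma 3.5.** *Let $W=1$ and $R\ge1$. On a dyadic interval $\mathcal I$, with $\bar E=\sup_{\mathcal I}E$,*
$$\int_{\mathcal I}\int\rho_R(v^6)_R\lesssim\frac{T\bar E}{R^2}+\frac{R^2}T+\bar E^{1/2}. \tag{3.9}$$

*Proof.* Take $R'=R^2$. When $\mathcal M$ is differentiated using (2.6), the third derivatives cancel. This leaves
$$\mathcal M'=\mathcal B_R-\mathcal B_{R'}+\mathcal O(\mathcal K).$$
By (2.10), $\int_{\mathcal I}\mathcal K\le T^{-1/2}\le\bar E^{1/2}$.

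We have
$$R^2|\mathcal E_R|\lesssim\rho_R\big(v^4+|v\Lambda|/t+|x|\rho/t\big)_R+|\rho_x|_R^2 .$$
The inequalities of Hölder and Young, (3.5) and $\int v^4\lesssim E^{1/2}$ then give
$$\int|\mathcal E_R|\lesssim R^{-2}(E+RE^{1/2}/t)\lesssim E/R^2+t^{-2}.$$
By (3.7), $\mathcal B_R\ge\int\rho_R(v^6)_R-C(E/R^2+t^{-2})$. Since $\rho_{R'}\lesssim1/R'$, (3.7) and (3.8) also give $\mathcal B_{R'}\lesssim E/R'+R'/t^2$.

It remains to bound $\mathcal M$. By (3.6), and because $a$ and $a''$ are odd,
$$\mathcal M=\frac1{6t}\iint a(x-y)\rho(x)\big[(x-y)\rho(y)+2(v\Lambda)(y)\big]dx\,dy .$$
Thus $|\mathcal M|\lesssim R'/t+E^{1/2}$. Integration in time proves (3.9). $\square$

**Proposition 3.6.** *For $t\ge t_1$ we have $E\lessapprox t^{-1}$. Consequently*
$$\|\mathfrak u\|_4\lessapprox t^{-1/4},\qquad\|u\|_{W^{2,\infty}}\lessapprox t^{-1/3},\qquad\|v\|_\infty\lessapprox t^{-1/5}. \tag{3.10}$$

*Proof.* Let $A$ be a large constant. On a dyadic interval choose $R=A\bar E^{-1/4}$ and $\mu=A^{-1/2}\bar E^{1/4}$. Partition $\mathbb R$ into intervals $J$ of length $R$, and put $M_J=\int_J\rho$. The Gagliardo–Nirenberg inequality gives
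$$\int_Jv^6\lesssim M_J^{5/3}\|\rho_x\|_{L^2(J)}^{4/3}+M_J^3/R^2 .$$
Since $\sum M_J\lesssim1$, the intervals with $M_J\le\mu$ contribute at most
$$C(\mu^{4/3}\bar E^{2/3}+\mu^2/R^2)\lesssim A^{-2/3}\bar E$$
to $\int v^6$. The other intervals contribute at most $C(R/\mu)\int\rho_R(v^6)_R$. By (3.9) and $T\bar E\ge1$,
$$\int_{\mathcal I}\int v^6\lesssim A^{-1/2}T\bar E+A^{7/2}.$$

Let $P(T)$ be the supremum of $(I/t)_+$ on $[t_1,T]\cap[0,T_*)$. By Lemma 3.3, $P(t_1)\lesssim1$ and
$$P(2T)\le P(T)+CA^{-1/2}P(2T)+C_{A,\eta}T^\eta .$$
If $A$ is large in terms of $\eta$, iteration gives $P(T)\lesssim T^{2\eta}$. Hence $E\lessapprox t^{-1}$. The bounds (3.10) follow from (3.5), Lemma 3.1 and interpolation. $\square$

### 3.4 The Green function

Define
$$\ell(x)=\begin{cases}E^{-1/5},&|x|\le tE^{2/5},\\ x^2/(2t^2E+2|x|),&|x|>tE^{2/5}.\end{cases}$$

**Lemma 3.7.** *For $t\ge t_1$, the oscillation of $\log\psi$ on $[x-\ell(x),x]$ is $\mathcal O(1)$, and*
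$$G(x)\lessapprox t^{159/160}+|x|. \tag{3.11}$$

*Proof.* For $|x|\le tE^{2/5}$, the first claim follows from $|v|\lesssim E^{1/5}$. Otherwise $k^2$ is comparable to $|x|/t$ on the interval. Write $v=3t(v_{xx}-w)/x$ and integrate by parts. On any subinterval,
$$\Big|\int v\Big|\lesssim k^{-2}\big((kE)^{1/3}+(\ell E)^{1/2}+\ell/t\big)\lesssim1 .$$

Next we bound $X_0$. Let $\alpha=\|v\|_\infty$. Since $\|\rho_x\|_2^2\le4E$, we have $\rho\ge\alpha^2/2$ on an interval of length $\alpha^4/(16E)\lesssim t^{1/5}$. With $R=T^{1/4}$, this gives
$$\alpha^{16}\lesssim E^2R\int\rho_R(v^6)_R .$$
By (3.9), $T^{-1}\int_{\mathcal I}\alpha^{16}\lessapprox T^{-13/4}$. Hölder's inequality gives $\int_{\mathcal I}\alpha^2\lessapprox T^{19/32}$. Also $\int_0^{t_1}\alpha^2\lesssim t_1^{1/10}$. Hence $X_0\lessapprox t^{19/32}$.

Since $\varepsilon^{-1}\le t^{3/5}$, (3.2) gives $G\lessapprox t^{2/5}X_0+|x|$. This is (3.11). $\square$

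### 3.5 Contribution from the perturbation

Put $\theta(t)=t\|\mathfrak u\|_\infty^3+t^{-1/160}$. By (3.10), $\theta\lessapprox1$.

**Proposition 3.8.** *For $t\ge t_1$,*
$$\mathcal N\lessapprox\delta\theta^{1/3}/t,\qquad\|S\|_1\lessapprox\delta t^{-23/15},\qquad|h-\Gamma|\lessapprox t^{-2}+(t\ell(x))^{-1}. \tag{3.12}$$

*Proof.* As noted after Lemma 3.1, in integrals containing $\mathfrak u$ we may assume $|x|\lessapprox t$. There $k\lessapprox1$, and the functions $w$, $vv_x$, $v_x^2$, $\mathfrak u^2/k$ and $1/t$ have $L^2$ norms $\lessapprox t^{-1/2}$. By (3.5) and (3.11), we also have there
$$G\mathfrak u^3/k\lessapprox\theta,\qquad Gk^2|v|^3\lesssim GE\lessapprox1. \tag{3.13}$$

**Step 1: An integration by parts.** Let $\omega=u_{xx}-xu/3t$. Apply $\partial_x^2-x/3t$ to $(1+\gamma\partial_x)u=v_x+v^2-\gamma^2u^2$. This gives
$$(1+\gamma\partial_x)\omega=(w+vv_x-2\gamma^2uu_x)_x+v_x^2+vw+\frac{\gamma^2xu^2+v-\gamma u}{3t}.$$
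The operator $\gamma\partial_x(1+\gamma\partial_x)^{-1}$ is bounded on $L^2$ and maps $\mathbf 1_{x<0}$ into $L^2$. Hence $\|\gamma\omega\|_2\lessapprox t^{-1/2}$.

Let $g_1'=(1+2\gamma^2u)g_0$ and $g_2'=ug'$, with $g_1(0)=g_2(0)=0$. Then $\Gamma U_x=\partial_xB_0+Z_0$, where
$$B_0=\delta\Big(g_1+\gamma g_0u_x+\frac{\gamma^2xg_2}{3t}\Big),\qquad Z_0=\delta\gamma^2\Big(g'u_x\omega-\frac{g_2}{3t}\Big).$$
These satisfy $|B_0|\lessapprox\delta\mathfrak u^6$ and $|Z_0|\lesssim\delta\mathfrak u^5(\gamma|\omega|+1/t)$.

Let $n=3x/(tk^4)$, so that $|n|\lesssim k^{-2}$ and $|n_x|\lesssim1/(tk^4)$. By the definitions of $k$ and $w$,
$$v=n(U_x-2vv_x-w)+E^{4/5}v/k^4 .$$
Therefore $v\Gamma=B_x+2vB+Z$, where
$$B=nB_0,\qquad Z=nZ_0-n_xB_0-n\Gamma(2vv_x+w)-2vB+E^{4/5}v\Gamma/k^4 .$$
Formulas (2.9) and (2.5) become
$$\int\Gamma_x\varphi^2=\int(4B-2\Gamma)\varphi D\varphi-2Z\varphi^2,\qquad h=\Gamma-2B+2\psi^{-2}\int_x^\infty\psi^2Z. \tag{3.14}$$

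**Step 2: Bounds for $\mathcal D$ and $\mathcal K$.** By (3.13),
$$\|G\mathfrak u^5/k^2\|_2\lessapprox\theta t^{-1/2},\qquad\|G^{1/2}(|\Gamma|+|B|)\|_2\lessapprox\delta\theta^{1/2}/t .$$
Since $\mathfrak u\lesssim k^2$, the first three terms of $Z$ contribute $\lessapprox\delta\theta/t$ to $\int G|Z|$.

In the last two terms we factor out $\delta\mathfrak u^4/k^2$, whose integral is $\lessapprox\delta/t$. Since $E\le k^5$, the remaining factors satisfy
$$G|v|\mathfrak u^2=(G\mathfrak u^3/k)^{2/3}(Gk^2|v|^3)^{1/3}\lessapprox\theta^{2/3},$$
$$G|v|\mathfrak uE^{4/5}/k^2\le(G\mathfrak u^3/k)^{1/3}(Gk^2|v|^3)^{1/3}(GE)^{1/3}\lessapprox\theta^{1/3}.$$
Thus $\int G|Z|\lessapprox\delta\theta^{1/3}/t$, and (3.14) gives $\mathcal D\lessapprox\delta\theta^{1/3}/t$.

We have $\|\Gamma\|_1+\|B\|_1\lessapprox\delta t^{-4/3}$, so (3.14) also gives $\|h\|_1\lessapprox\delta/t$. The pointwise bound in (3.12) follows from $|B|\lessapprox t^{-2}$ and from
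$$\psi(y)^2/\psi(x)^2\lesssim G(y)/\ell(x),\qquad y\ge x,$$
which is a consequence of Lemma 3.7.

Finally, $\|e\|_\infty+\|v^3-vv_x\|_\infty\lessapprox t^{-8/15}$ and $\|v_x\Gamma_x\|_1\lessapprox\delta t^{-5/3}$. Hence $\|S\|_1\le\mathcal K\lessapprox\delta t^{-23/15}$.

**Step 3: The bound for $\mathcal R$.** By (2.2), Lemma 3.1 and interpolation, $\|\Gamma\|_{H^2}\lessapprox\delta\theta t^{-3/2}$. The terms $t\int v^2h$ and $\int\Gamma(2x+12tU)$ are $\lessapprox\delta t^{-1/3}$. Also
$$t\Big|\int x\Gamma U_x\Big|=t\Big|\int(xZ_0-B_0)\Big|\lessapprox\delta\theta .$$

Write $U_x=xv/3t+w_*$, where $w_*=w+2vv_x$. Since $k^2|v|\mathfrak u^2\lessapprox\theta^{2/3}/t$, we get $t^2|\int\Gamma UU_x|\lessapprox\delta\theta^{2/3}$. Lastly,
$$t^2\int\Gamma U_{xxx}=t^2\int\Gamma_{xx}w_*+\frac t3\int\Gamma(xU_x-2xvv_x+2v_x),$$
and the preceding bounds show that each term is $\lessapprox\delta\theta$ in absolute value.

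Hence $|\mathcal R|\lessapprox\delta\theta^{2/3}$. Together with Step 2 and (3.10), this proves (3.12). $\square$

### 3.6 A gain in the time average

The bound $\theta\lessapprox1$ just fails to make $\mathcal N$ integrable. We obtain the missing power of $t$ from the Morawetz functional, now localized away from the front.

**Proposition 3.9.** *There is an absolute $c_1>0$ such that $\int_{\mathcal I}\theta\,dt\lesssim T^{1-c_1}$ on every dyadic interval.*

*Proof.* Fix a small $c>0$ and assume that $T$ is large. Let $W=W_0(x/t)$, where $0\le W_0\le1$ equals $1$ on $[-T^c,-T^{-c}]$, is supported in $[-2T^c,-T^{-c}/2]$, and satisfies $|W_0^{(n)}|\lesssim T^{nc}$. Take $R=T^{3/8}$ and $R'=T^{1/2}$.

On $\operatorname{supp}W$, Lemma 3.4 and $v_{xx}=xv/3t+w$ give $|v|\lesssim_cT^{-1/3}$ and $\|\sigma\|_{L^2}\lesssim_c1$. They also give
$$\|(\rho,\,e,\,\rho_x,\,e_x,\,v\sigma,\,w,\,\Lambda/t)\|_{L^2(\operatorname{supp}W)}\lesssim_cT^{-1/2}. \tag{3.15}$$

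**Step 1: A space-time estimate.** Since $W_t=-(x/t)W_x$, (2.6) becomes
$$(\partial_t+\partial_x^3)(W\rho)=(3We)_x-W_x\big(\tfrac xt\rho+3e\big)+3(W_x\rho_x)_x+W_{xxx}\rho+W(\Gamma-h)_x,$$
$$(\partial_t+\partial_x^3)(We)=(Wj)_x-W_x\big(\tfrac xte+j\big)+3(W_xe_x)_x+W_{xxx}e+WS .$$
By (3.6),
$$\tfrac xt\rho+3e=\frac{v\Lambda}t+\tfrac32\rho_{xx},\qquad\tfrac xte+j=\frac{\sigma\Lambda}t+6v^2v_x^2+v^6+\tfrac x{2t}\rho_{xx}+\tfrac32(v^4)_{xx}.$$
On $\operatorname{supp}W$, (3.12) gives $|h-\Gamma|\lesssim_cT^{-2}$. So in each equation, the terms after the first on the right have the form $f+\partial_x\tilde f$ with $\|f\|_1+\|\tilde f\|_2\lesssim_cT^{-3/2}$. Since $\|a\|_2\lesssim T^{1/4}$, (3.15) yields
$$|\mathcal M'-\mathcal B_R+\mathcal B_{R'}|\lesssim_cT^{-7/4}.$$

Moving the two derivatives in $\mathcal E_R$ onto $\chi_RW$ gives $\int|\mathcal E_R|\lesssim_cR^{-2}T^{-1}=T^{-7/4}$. Also $\rho_{R'}\lesssim_cT^{-3/4}$, so (3.7) and (3.8) give $\mathcal B_{R'}\lesssim_cT^{-7/4}$.

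Insert $e=-x\rho/3t+v\Lambda/3t+\rho_{xx}/2$ into $\mathcal M$. Symmetrize the first term, and integrate by parts once in the third. By (3.15), the three terms are $\lesssim_cT^{-1}$, $T^{-3/4}$ and $T^{-1}$ respectively. Integration in time now gives
$$\int_{\mathcal I}\int\rho_R(v^2v_x^2)_R\lesssim_cT^{-3/4}. \tag{3.16}$$

**Step 2: Large values are rare.** Suppose that $|U(x_0,t)|\ge T^{-1/3-c/10}$. Lemmas 3.1 and 3.4 imply $2T^{-c}\le|x_0|/t\le T^c/2$, and then $|v_x(x_0)|\ge\frac12T^{-1/3-c/10}$.

We must have $x_0<0$. Otherwise (3.5) would show that $v$ and $v_{xx}$ have $L^2$ norms $\lesssim_cT^{-1/2}$ on $[x_0,x_0+1]$, contradicting the size of $v_x(x_0)$.

Put $\kappa^2=-x_0/3t$ and $J=[x_0,x_0+T^{1/3-c}]$. Then $W=1$ on $J$, and
$$v_{xx}+\kappa^2v=w+(x-x_0)v/3t .$$
The right side has $L^1(J)$ norm $\lessapprox T^{-1/3-c/2}$. Hence on $J$,
$$v_x+i\kappa v=(v_x+i\kappa v)(x_0)\,e^{i\kappa(x-x_0)}(1+o(1)).$$
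Since $J$ contains many periods, $\int_Jv^2\gtrsim T^{-1/3-Cc}$ and $\int_Jv^2v_x^2\gtrsim T^{-1-Cc}$. As $|J|\le R$, it follows that
$$\int\rho_R(v^2v_x^2)_R\gtrsim T^{-41/24-Cc}.$$

By (3.16), such times form a set of measure $\lesssim_cT^{23/24}$, and on this set $\theta\lessapprox1$. At all other times $\theta\lesssim T^{-3c/10}+T^{-1/160}$. Fixing $c$ small proves the claim. $\square$

### 3.7 Proof of Theorem 1.1(a) and (b)

For $t\le t_1$ we have $X_0\lesssim t_1^{1/3}$. So (3.2) with $\ell=1$ gives $G\lesssim t_1^{1/3}(|x|+t_1)$. By (2.2), (2.5), (2.9) and Lemma 3.1, $\mathcal N\lesssim\delta(\varepsilon^4+\varepsilon^5t_1^{11/6})$. These times contribute $\mathcal O(\delta\varepsilon^{5/18})$ to $\int\mathcal N$.

For $T\ge t_1$, Propositions 3.8 and 3.9 and Hölder's inequality give
$$\int_T^{T_*}\mathcal N\lesssim\delta T^{-c_1/4}. \tag{3.17}$$
Hence $\int_0^{T_*}\mathcal N\le1/2$ when $\varepsilon\delta$ is small.

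If $T_*$ were finite, (3.1) would pass to the limit $t\to T_*$, so $u(T_*)$ would be admissible. Then (2.10) would hold beyond $T_*$, a contradiction. This proves (a), and (b) follows from (3.10). $\square$

## 4. Painlevé asymptotics in the transition region

From now on $t$ is large, and constants may depend on the solution.

### 4.1 Decay ahead of the front

**Lemma 4.1.** *For all $c>0$ and all $n,N$, we have $|\partial_x^nU(x,t)|\lesssim x^{-N}$ on $x\ge t^{1/3+c}$.*

*Proof.* Given $x_0\ge t^{1/3+c}$, put $\mu=x_0^{-1/(1+3c)}\le t^{-1/3}$ and $m(x)=\log(1+e^{\mu(x-x_0)})$. Then $0\le m''\le\mu m'$ and $|m'''|\le\mu^3m$. Since $m'$ is increasing, (2.5) and (2.6) give
$$\frac d{dt}\int m\rho\le\mu^3\int m\rho-3\int m'e+2\int m'G|v\Gamma| .$$
By (2.3), $\int m'\mathfrak u^2\lesssim\int m'e$. By (3.10) and (3.13), $G|v|\mathfrak u^3\lessapprox t^{-1/5}$. So after a fixed time $t_2$, the last term is absorbed by the preceding one.

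Since $v(t_2)$ decreases rapidly at $+\infty$, we obtain
$$\int_{x_0}^\infty v(t)^2\lesssim\int mv(t_2)^2\lesssim x_0^{-N}.$$
All Sobolev norms of $v$ are bounded, by Lemma 3.1 and $v_x=U-v^2$. Interpolation completes the proof. $\square$

Fix a small $c>0$. Let $V=\zeta(xt^{-1/3-c})U$, where $\zeta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Put
$$f=V_t+V_{xxx}-6VV_x .$$
By Lemma 4.1, $V-U$ and $f-\Gamma_x$ are $\mathcal O((t+|x|)^{-N})$. By (2.4), the form $Q_V$ of $-\partial_x^2+V$ is then at least $Q/2$, so this operator has no eigenvalues. Polarization and (2.2) give, for complex $\varphi$,
$$\Big|\int f\varphi^2\Big|\lesssim(\mathcal D+t^{-2})Q_V(\varphi),\qquad\|f\|_\infty\lessapprox\theta t^{-5/3}. \tag{4.1}$$

### 4.2 The reflection coefficient

For $\operatorname{Im}z>0$, let $\Phi$ be the solution of $-\Phi''+V\Phi=z^2\Phi$ that decays at $-\infty$ and satisfies
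$$\Phi=e^{-izx}+r(z,t)e^{izx},\qquad x\ge2t^{1/3+c}.$$
Then $r$ is the analytic continuation of the right reflection coefficient of $V$. It is continuous up to $\mathbb R$ and is $\mathcal O(1/|z|)$ in horizontal strips [3]. The standard variation formula [16] reads
$$r_t=8iz^3r+\frac1{2iz}\int f\Phi^2. \tag{4.2}$$

**Proposition 4.2.** *Let $X=T^{1/3+c}$. There is an absolute $c_2>0$ such that, for $\operatorname{Im}z=1/X$,*
$$|r(z,T)+e^{8iz^3T}|\lesssim_cT^{-c_2}(1+T^{1/3}|z|)^{-5/2}. \tag{4.3}$$

*Proof.* For $t\le T$, write $\Phi=\Phi_1+(1-\zeta(x/2X))e^{-izx}$. Then $\Phi_1\in H^2$, and $\Phi_1=\Phi$ on $\operatorname{supp}f$. Moreover,
$$\|(-\partial_x^2+V-z^2)\Phi_1\|_2\lesssim|z|X^{-1/2}.$$
Pair this expression with $\Phi_1$, multiply by $\bar z$, and take imaginary parts. This gives $Q_V(\Phi_1)+|z|^2\|\Phi_1\|_2^2\lesssim|z|^2X^{1/2}\|\Phi_1\|_2$. Hence
$$\|\Phi_1\|_2^2\lesssim X,\qquad Q_V(\Phi_1)\lesssim|z|^2X. \tag{4.4}$$

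Put $t_0=T^{1/6}$ and $\hat z=T^{1/3}|z|\ge T^{-c}$. Apply (2.4) and (3.11) to $\Phi_1$ at time $t_0$ and at the point $x=2t_0^{1/3+c}$. We obtain
$$|r(z,t_0)+1|\lesssim|z|(t_0X)^{1/2}\lesssim_cT^{-1/12}\hat z .$$

By (4.2),
$$r(z,T)+e^{8iz^3T}=e^{8iz^3(T-t_0)}\big(r(z,t_0)+e^{8iz^3t_0}\big)+\frac1{2iz}\int_{t_0}^Te^{8iz^3(T-t)}\int f\Phi_1^2\,dx\,dt .$$
For $0\le t\le T$ we have $|e^{8iz^3t}|\lesssim e^{-24t|z|^2/X}$. We estimate three contributions.

- The first term is $\lesssim_cT^{-1/12}(\hat z+\hat z^3)e^{-T^{-c}\hat z^2}$.
- By (3.17), (4.1) and (4.4), the integral over $[t_0,T/2]$ contributes $\lesssim_cT^{-c_1/24}\hat z\,e^{-T^{-c}\hat z^2}$.
- On $[T/2,T]$, Proposition 3.9 and (4.1) give $\|f\|_{L^4_tL^\infty_x}\lesssim_cT^{-17/12-c_1/4}$. By Hölder's inequality and (4.4), this part contributes
$$\lesssim_c\frac X{|z|}\Big(\frac X{|z|^2}\Big)^{3/4}T^{-17/12-c_1/4}\lesssim_cT^{-c_1/4}\hat z^{-5/2}.$$

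Together these prove (4.3). $\square$

### 4.3 Proof of Theorem 1.1(c)

Let $\lambda=(3T)^{1/3}$ and
$$\Omega(s)=\frac\lambda\pi\int_{\mathbb R}r(z,T)e^{2i\lambda sz}dz .$$
Write $\Omega_s=\Omega(s+\cdot)$, and let $\mathbf H_s$ be the operator on $L^2(0,\infty)$ with kernel $\Omega(s+y+y')$. Since $V$ has no bound states, the Marchenko equation [3] gives
$$V(\lambda s,T)=\lambda^{-2}\,\partial_s\Big[\Omega(s)-\big\langle\Omega_s,(1+\mathbf H_s)^{-1}\Omega_s\big\rangle\Big]. \tag{4.5}$$

Move the contour in the definition of $\Omega$ to $\operatorname{Im}z=1/X$. The term $-e^{8iz^3T}$ contributes exactly $-\operatorname{Ai}(s)$. By (4.3), the remainder $d=\Omega+\operatorname{Ai}$ satisfies
$$|d(s)|+|d'(s)|\lesssim_cT^{-c_2}e^{-2\lambda s/X}.$$
Here $\lambda/X$ is comparable to $T^{-c}$. So for $s\ge-C$, the $L^2$ norms of $d_s$ and $d'_s$ are $\lesssim_cT^{-c_2}$, as are the Hilbert–Schmidt norms of the corresponding Hankel operators.

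By Appendix A, $1+\mathbf H_s$ is uniformly invertible on $s\ge-C$ when $\Omega$ is replaced by $-\operatorname{Ai}$. Fix $c$ small. The resolvent identity, (4.5) and (A.2) give
$$V(\lambda s,T)=\lambda^{-2}\big(p(s)^2-p'(s)+\mathcal O(T^{-c_2/2})\big),\qquad s\ge-C .$$
By Lemma 4.1 the same formula holds for $U$. This proves (1.4) when $\gamma=0$.

If $\gamma>0$, use (2.3). The range $x-y>T^c$ is negligible. On the remaining range, $\gamma\int_y^xu$ and the change in $s$ are both $\lesssim_cT^{-1/3}$. Thus $u$ has the same expansion, after decreasing the exponent $\tau>0$ if necessary. $\square$

## Appendix A. The Painlevé II model

Hastings and McLeod [12] proved that the solution $p$ of $p''=2p^3+sp$ with $p\sim\operatorname{Ai}$ at $+\infty$ exists on all of $\mathbb R$. Let $\mathbf A_s$ be the operator on $L^2(0,\infty)$ with kernel $\operatorname{Ai}(s+y+y')$. The formulas of Tracy and Widom [23] and Ferrari and Spohn [8] state that
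$$\det(1-\mathbf A_s)=\exp\Big(-\frac12\int_s^\infty\big[p(y)+(y-s)p(y)^2\big]dy\Big). \tag{A.1}$$
In particular, $1-\mathbf A_s$ is invertible for every real $s$. Since $\mathbf A_s$ is norm continuous and tends to $0$ as $s\to+\infty$, the inverse is bounded uniformly on $s\ge-C$.

The bracket in (4.5) equals $-2\partial_s\log\det(1+\mathbf H_s)$; this is the usual determinant form of the Marchenko solution. For $\Omega=-\operatorname{Ai}$, (A.1) therefore gives
$$-\operatorname{Ai}(s)-\big\langle\operatorname{Ai}_s,(1-\mathbf A_s)^{-1}\operatorname{Ai}_s\big\rangle=-p(s)-\int_s^\infty p(y)^2dy. \tag{A.2}$$
The derivative of the right side is $p^2-p'$.
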